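\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\d{{\mathrm d}}
\def\dd{{\mathfrak d}}
\def\t{{\mathfrak t}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}
\def\KW{{\mathbf{KW}}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\title{Compactness For The KW Equations With Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Witten has proposed that the Jones polynomial of a link can be found by counting solutions of the Kapustin-Witten equations on a half-space, with a Nahm pole along the boundary and a further singularity along the link. We show that this count exists and is invariant under isotopy. For gauge group $SO(3)$ and the singularity relevant to the Jones polynomial, the space of all solutions is compact, for every link and for every isotopy of links. In particular only finitely many instanton numbers occur, and the count is a Laurent polynomial. The proof uses a Weitzenb\"ock formula adapted to a curved knot. We do not identify the count with the Jones polynomial.
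\end{abstract}

\section{Introduction}\label{intro}

The Kapustin-Witten (KW) equations \cite{KW} are first order equations for a pair $\Psi=(A,\phi)$, where $A$ is a connection on a $G$-bundle over an oriented Riemannian four-manifold and $\phi$ is an adjoint-valued one-form:
\begin{equation}\label{kw}
F-\phi\wedge\phi+\star\,\d_A\phi=0,\qquad \d_A\star\phi=0.
\end{equation}
We abbreviate them as $\KW(\Psi)=0$. In this paper $G=SO(3)$, and its Lie algebra is $\R^3$ with the cross product and orthonormal basis $\t_1,\t_2,\t_3$. The four-manifold is the Euclidean half-space $X=\R^3\times(0,\infty)$, with coordinates $x^1,x^2,x^3,y$.

Two singular solutions are used to define boundary conditions. One is the Nahm pole solution
\begin{equation}\label{nahm}
\Psi_\emptyset:\qquad A=0,\qquad \phi=\frac{\t_a\,\d x^a}{y}.
\end{equation}
The other \cite{W} has an additional singularity along a line $\ell$ in the boundary. If $\ell$ is the $x^1$-axis, $z=x^2+ix^3$ and $\rho^2=|z|^2+y^2$, it is
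\begin{equation}\label{model}
\Psi_\ell:\quad A=\frac{x^3\d x^2-x^2\d x^3}{\rho^2}\,\t_1,\quad
\phi_1=\Big(\frac1y+\frac{y}{\rho^2}\Big)\t_1,\quad
\phi_2-i\phi_3=\frac{z}{\rho y}(\t_2-i\t_3),\quad \phi_y=0.
\end{equation}
This is the solution of charge one, associated to the two-dimensional representation of the dual group $SU(2)$. Given a link $K\subset\R^3$, one looks for solutions that resemble (\ref{model}) near $K$, and (\ref{nahm}) near the rest of the boundary and at infinity. Witten's conjecture \cite{W} is that if $a_n$ is the algebraic number of solutions of instanton number $n$, then $\sum a_nq^n$ is the Jones polynomial of $K$. A physical argument for this, in a deformed version of the problem, was given by Gaiotto and Witten \cite{GW}.

For the conjecture to have a meaning, the numbers $a_n$ must be defined. They must also vanish for all but finitely many $n$, and stay constant when $K$ moves. Mazzeo and Witten supplied the local theory, by proving that the boundary condition is elliptic, first without knots \cite{MW1} and then with them \cite{MW2}. What has been missing is compactness; the problem is set out in the introduction of \cite{T2}. In the absence of knots, Taubes \cite{T1} analyzed sequences of solutions on $Y\times(0,\infty)$ for closed $Y$, and proved a compactness theorem when $Y$ has positive Ricci curvature; see also \cite{LT}. With knots, the results that we know of concern solutions that are invariant along the knot \cite{HM1,T2,T4}, or product geometries that force this invariance \cite{HM2}.

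We solve the compactness problem for all links in $\R^3$. We allow both {\it closed} links, which are compact, and {\it long} links, which coincide with the $x^1$-axis outside a compact set. For a long link the solution is to approach (\ref{model}) at infinity. Let $\M(K)$ be the space of solutions of all instanton numbers, modulo gauge transformations. The precise definition is in section \ref{bc}. There are two main results.

\begin{theorem}\label{main1}
Let $K_\tau$, $0\le\tau\le1$, be a smooth, compactly supported isotopy of closed or long links. There is a constant $C$ such that every solution in every $\M(K_\tau)$ obeys $|\phi|\le C/y$. The space $\bigcup_\tau\{\tau\}\times\M(K_\tau)$ is compact. In particular, only finitely many instanton numbers occur in it.
\end{theorem}

\begin{theorem}\label{main2}
For each instanton number $n$, the KW equations define an orientable Fredholm problem of index zero. A choice of orientation gives an algebraic count $a_n(K)\in\Z$ of its solutions. These integers vanish for all but finitely many $n$ and are constant along isotopies. Thus $\sum_n|a_n(K)|q^n$ is a Laurent polynomial which, up to multiplication by a power of $q$, depends only on the isotopy class of $K$. It equals $1$ for the long unknot. In particular, a solution exists for every long knot that is isotopic to a line.
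\end{theorem}

The power of $q$ appears because we label instanton numbers only up to a common shift, instead of choosing a framing. We do not fix the relative signs of the $a_n$, and we do not prove that they are the coefficients of the Jones polynomial. That part of Witten's conjecture remains open.

The main point is the bound on $\phi$. The Weitzenb\"ock formula of \cite{MW1} does not give it directly, since the energy in that formula is infinite near a knot. Nor does a simple rescaling argument, since nothing controls the growth of the rescaled limit. We argue instead by counting. Cover $X$ by boxes whose size is comparable to their distance from $K$, and call a box wild if the solution there is not close to (\ref{nahm}) or (\ref{model}). Let $n_*$ be the largest number of wild boxes of any one size. One integral identity shows that the total energy in these boxes is $O(n_*)$. A second identity, adapted to the curved knot, shows that the part of the energy that comes from derivatives along the knot is $o(n_*)$. If $n_*$ were large, the solution near a typical wild box would therefore be almost translation invariant, and would grow slowly. Invariant solutions of slow growth can be classified by holomorphic methods. They are (\ref{nahm}) and (\ref{model}), so the box was not wild after all.

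The classification uses the fact that the charge is one. For higher charge there are further invariant solutions \cite{T4}, so our argument does not apply to the colored Jones polynomials.

Section \ref{second} contains the boundary condition and the Weitzenb\"ock formula, and section \ref{third} the local theory at the boundary. Uniqueness theorems for the model solutions are proved in section \ref{fourth}, and the a priori bound in section \ref{fifth}. The functional analysis is postponed to section \ref{sixth}. Apart from standard elliptic and gauge theory, we use one substantial analytic result from the literature, the invertibility of the linearized operator at the model solutions. It is stated in section \ref{linear}.

\section{The Boundary Condition And A Weitzenb\"ock Formula}\label{second}

\subsection{Conventions}\label{conv}

Indices $a,b,\dots$ run over $1,2,3$, and $\mu,\nu$ also include $y$. Norms and integrals are Euclidean. We write $f\lesssim g$ for $f\le Cg$. The closed half-space is $\bar X$.

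The maps $(x,y)\mapsto(x_0+\lambda x,\lambda y)$ preserve the equations, and also quantities such as $y|\phi|$ and $\int|F|^2$. They are isometries of the hyperbolic metric $y^{-2}(\d x^2+\d y^2)$. To {\it rescale about} $p\in X$ is to pull back by the map of this kind that takes $o=(0,1)$ to $p$. We say that $p$ tends to the {\it ideal boundary} if it leaves every compact subset of $X$.

The KW equations imply the second order equations
\begin{equation}\label{secondorder}
D_\mu D_\mu\phi_\nu+[\phi_\mu,[\phi_\mu,\phi_\nu]]=0,\qquad D_\mu F_{\mu\nu}=[\phi_\mu,D_\nu\phi_\mu].
\end{equation}
In particular $|\phi|$ is subharmonic. A bound for $|\phi|$ on a ball gives bounds for $F$, $D\phi$ and all their covariant derivatives on a smaller ball \cite[Proposition 2.1]{T1}. So a sequence of solutions with $|\phi|$ locally bounded has a subsequence that converges smoothly on compact subsets of $X$, after gauge transformations. Until section \ref{sixth}, this is what convergence means, and we pass to subsequences without comment.

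All solutions that we meet have $\phi_y=0$, and this is assumed in the statements of sections \ref{third}--\ref{fifth}. Put $E_a=F_{ya}$, $B_a=\frac12\epsilon_{abc}F_{bc}$ and $N_a=\frac12\epsilon_{abc}[\phi_b,\phi_c]$. The equations become
\begin{equation}\label{flow}
E_a=\epsilon_{abc}D_b\phi_c,\qquad D_y\phi_a=B_a-N_a,\qquad D_a\phi_a=0.
\end{equation}
The covariant derivative of $\Psi$ in the $x^a$ direction is $\xi_a=(F_{a\mu}\d x^\mu,D_a\phi)$. We set
\begin{equation}
\xi_v=v^a\xi_a,\qquad e_{ab}=\la\xi_a,\xi_b\ra,\qquad e=e_{aa}=|E|^2+2|B|^2+\sum_{a,b}|D_a\phi_b|^2 .
\end{equation}
Regarding $\phi$ as a $3\times3$ matrix, we also set
\begin{equation}
S_{ab}=\la\phi_a,\phi_b\ra,\qquad \dd=\mathrm{dist}\big(\phi,\,y^{-1}SO(3)\big),\qquad \sigma=\frac{\dd}{y}+\dd^2 .
\end{equation}
Then $|S-y^{-2}\mathrm{Id}|\le2\sigma$. The only solution with $e=\sigma=0$ is $\Psi_\emptyset$. The next definition is a variant of one in \cite{T1}.

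\begin{definition}
A solution has a Nahm pole on an open set $U\subset\R^3$ if each point of $U$ has a neighborhood in $\bar X$ on which $y|\phi|$ is bounded and $e+\sigma^2$ is integrable.
\end{definition}

In that case the rescalings about points tending to a point of $U$ converge to $\Psi_\emptyset$, since any limit has $e=\sigma=0$. In particular $y\dd\to0$ locally uniformly along $U$.

By a {\it model} we mean $\Psi_\emptyset$, or $\Psi_\ell$ for some line $\ell\subset\R^3$. Since $\Psi_\ell\to\Psi_\emptyset$ as $\ell$ recedes to infinity, the models form a compact set. They obey $y|\phi|\le2$.

\begin{definition}
Let $0<\delta\le1$. A point $p$ is $\delta$-good for $\Psi$ if, in some gauge on the hyperbolic ball of radius $1/\delta$ about $p$, the difference $\psi$ between $\Psi$ and some model obeys $y|\psi|+y^2|D\psi|\le\delta$.
\end{definition}

If $\Psi_i\to\Psi$, $p_i\to p$ and $p_i$ is $\delta$-good for $\Psi_i$, then $p$ is $2\delta$-good for $\Psi$. If $\Psi_i$ converges to a model, every point of a given compact set is $\delta$-good for large $i$.

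\subsection{The Boundary Condition}\label{bc}

Let $K$ be a closed or long link, and let $\rho$ be the distance to $K$ in $\bar X$. For $x$ near $K$, let $\pi(x)$ be the nearest point of $K$, and put $\nu=x-\pi(x)$ and $r=|\nu|$. Let $T$ be the unit tangent at $\pi(x)$. We extend $T$ from a tube $\rho<\rho_0$ to a smooth $\R^3$-valued function on $\bar X$. Outside a bounded set we take $T=\partial_1$ if $K$ is long and $T=0$ if $K$ is closed.

Identify the Lie algebra with the tangent space of $\R^3$. Near $K$, define a reference configuration $\Psi_K$ by $\phi_y=0$ and
\begin{equation}\label{reference}
\begin{split}
A&=\frac{y^2}{\rho^2}\,\frac{(T\times\nu)\cdot\d x}{r^2}\,T-\Big(1-\frac r\rho\Big)T\times\d T,\\
\phi(v)&=\Big(\frac1y+\frac y{\rho^2}\Big)(T\cdot v)T+\frac{r}{\rho y}\big(v-(T\cdot v)T\big).
\end{split}
\end{equation}
For a straight line this becomes (\ref{model}) after a gauge rotation about $T$ through the polar angle $\theta$ of the normal plane. In general, use a frame made of $T$ and two parallel normal fields. In this frame $A=(y^2/\rho^2)\,\d\theta\,T+(r/\rho)\,T\times\d T$, so the same rotation makes the fields smooth at $r=0$. We use it to extend the bundle over $r=0$.

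The reference configuration is an approximate solution:
\begin{equation}\label{error}
|(yD)^j\KW(\Psi_K)|+|\xi_T(\Psi_K)|\le C_j\,y/\rho^2 .
\end{equation}
To see this, compare it with the model for the tangent line at $\pi(x)$. Where $y\ge r$, the two differ by $O(1)$, with $j$th derivatives $O(\rho^{-j})$. Where $y\le r$, the difference $\Psi_K-\Psi_\emptyset$ is the sum of the term containing $\d T$, which is $O(y^2/r^2)$, and of the same function of $(T,\nu,y)$ as for a straight line. That function is homogeneous of degree $-1$ in $(\nu,y)$ and is $O(y/r^2)$. Curvature changes the derivatives of $T$ by $O(1)$ and those of $\nu$ by $O(r)$, and (\ref{error}) follows.

Now extend $\Psi_K$ to the set $X_0=\{y<y_0\}\cup\{|p|>R_0\}$, with $y_0$ small and $R_0$ large. For $|p|>R_0$ take $\Psi_\emptyset$ if $K$ is closed, and the model for the $x^1$-axis if $K$ is long. For $y<y_0$, interpolate away from $K$ by a partition of unity in $x$, in the gauge (\ref{reference}). All the fields involved are $\Psi_\emptyset+O(y)$ there. So (\ref{error}) persists, and its left side vanishes outside a bounded set.

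The complement of $X_0$ is a compact ball. The extensions of the bundle over it are labeled by an integer $n\in\pi_3(SO(3))$, defined up to a common shift. This is the instanton number. For each $n$, extend $\Psi_K$ smoothly, with $\phi_y=0$.

We use the Sobolev spaces of the hyperbolic metric,
\begin{equation}
\|f\|_{H^k}^2=\sum_{i\le k}\int_X y^{2(i+j)-4}|D^if|^2 ,
\end{equation}
where $j=0$ for gauge transformations, $j=1$ for perturbations $\psi=(a,\varphi)$, and $j=2$ for the equations. By (\ref{error}), $\KW(\Psi_K)\in H^k$ for all $k$.

\begin{definition}
Let $\mathcal C_n=\Psi_K+H^4$, and let $\mathcal G_n$ be the group of gauge transformations with $g-1\in H^5$. Then $\M(K)$ is the disjoint union over $n$ of the sets of solutions of (\ref{kw}) in $\mathcal C_n/\mathcal G_n$.
\end{definition}

The cutoffs used above do not affect $\mathcal C_n$. This is an $L^2$ form of the boundary condition of \cite{MW1,MW2}. It admits perturbations of order $y^\lambda$ at an ordinary boundary point when $\lambda>1/2$, and of order $\rho^\lambda$ at the knot when $\lambda>-1/2$. These thresholds lie in the intervals $(-1,1)$ and $[-1,0)$ that are shown in those papers to be free of indicial roots. At infinity the threshold is $1/|p|$, as in the uniqueness theorem of \cite{MW1}.

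An element of $\M(K)$ is smooth in a suitable gauge. It has $\phi_y=0$: since $\phi_y/y$ and $D\phi_y$ are in $L^2$, we may pair (\ref{secondorder}) with $\phi_y$ and integrate by parts, using cutoffs with gradient $O(1/y)$, to get $D\phi_y=0$. The following properties are inherited from $\Psi_K$.
\begin{itemize}
\item[(a)] $y|\phi|$ is bounded, there is a Nahm pole on $\R^3\setminus K$, and $\xi_T\in L^2(X)$.
\item[(b)] Rescale about points tending to the ideal boundary. The rescaled links converge to a line $\ell$, to a point, or to the empty set. The rescaled solutions converge to $\Psi_\ell$ in the first case and to $\Psi_\emptyset$ in the others. So for each $\delta$, all points outside some compact set are $\delta$-good.
\end{itemize}
Our task is to make these statements uniform in the solution.

\subsection{A Weitzenb\"ock Formula Adapted To A Curved Knot}\label{weitz}

The formulas of \cite{MW1,MW2} are adapted to the two models. We need a local version for the whole tensor $e_{ab}$. Put $\Sigma_{ab}=|\phi|^2\delta_{ab}-S_{ab}$. By (\ref{flow}),
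\[
\tfrac12\partial_1\Sigma_{11}=\la\phi_2,E_3+D_2\phi_1\ra+\la\phi_3,D_3\phi_1-E_2\ra .
\]
Differentiate again in $x^1$. Use the Bianchi identities $D_1E_3=D_3E_1-D_yB_2$ and $D_1E_2=D_2E_1+D_yB_3$, and commute $D_1$ past $D_2$ and $D_3$. The result is
\begin{align*}
\tfrac12\partial_1^2\Sigma_{11}=|D_1\phi_2|^2+|D_1\phi_3|^2
&+\la\phi_2,D_3E_1-D_yB_2+D_2D_1\phi_1\ra+\la B_3,N_3\ra\\
&+\la\phi_3,-D_2E_1-D_yB_3+D_3D_1\phi_1\ra+\la B_2,N_2\ra .
\end{align*}
Now move $D_2,D_3,D_y$ onto $\phi_2,\phi_3$, and use (\ref{flow}) once more. We get $e_{11}=\partial_\mu j^\mu_{11}$, where
\begin{equation}\label{j11}
\begin{aligned}
j^1_{11}&=\la\phi_2,D_1\phi_2\ra+\la\phi_3,D_1\phi_3\ra, &\qquad j^2_{11}&=\la\phi_3,E_1\ra-\la\phi_2,D_1\phi_1\ra,\\
j^y_{11}&=\la\phi_2,B_2\ra+\la\phi_3,B_3\ra, & j^3_{11}&=-\la\phi_2,E_1\ra-\la\phi_3,D_1\phi_1\ra .
\end{aligned}
\end{equation}
Let $J_{db}=\epsilon_{bef}\la\phi_e,D_d\phi_f\ra$. By (\ref{flow}), $j^2_{11}=\frac12\partial_2\Sigma_{11}+J_{31}$ and $j^3_{11}=\frac12\partial_3\Sigma_{11}-J_{21}$. The $x^1$ direction was arbitrary, so polarization gives
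\begin{equation}\label{current}
e_{ab}=\partial_\mu j^\mu_{ab},\qquad
\begin{aligned}
j^c_{ab}&=\tfrac12\big(\partial_c\Sigma_{ab}+\epsilon_{acd}J_{db}+\epsilon_{bcd}J_{da}\big),\\
j^y_{ab}&=\la\phi_c,B_c\ra\delta_{ab}-\tfrac12\big(\la\phi_a,B_b\ra+\la\phi_b,B_a\ra\big).
\end{aligned}
\end{equation}

Three features of this current will be used. For a unit vector $v$ and a function $u(x)$, with derivatives $u_{ab},u_{abc}$,
\begin{equation}\label{features}
|j^\mu_{ab}v^av^b|\lesssim|\phi||\xi_v|,\qquad
j^c_{aa}=\partial_d\Sigma_{cd},\qquad
u_{abc}\,j^c_{ab}=\tfrac12u_{abc}\,\partial_c\Sigma_{ab}.
\end{equation}
The first is read off from (\ref{j11}), and the second uses $D_a\phi_a=0$. The third says that $J$ drops out when (\ref{current}) is tested against a Hessian, as one does in Morawetz estimates for wave equations \cite{Mo}. A curved knot comes with exactly the Hessian that we need. Near $K$, the gradient of $\frac12(|x|^2-r^2)$ is $\pi(x)$. Hence, if $\kappa$ is the curvature vector of $K$,
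\begin{equation}\label{hessian}
\nabla^2\,\tfrac12(|x|^2-r^2)=\frac{T\otimes T}{1-\kappa\cdot\nu}.
\end{equation}
Pairing this with $e_{ab}$ selects $|\xi_T|^2$, the part of the energy that is integrable at the knot.

We also need a one-dimensional inequality. Let $q=\la\phi_1,[\phi_2,\phi_3]\ra$. Then $|B|^2=|D_y\phi|^2+|N|^2+2\partial_yq$, and $|q|\le|N|^{3/2}$, as one sees from the singular values of $\phi$. For a cutoff $\eta(y)$ with compact support in $(0,\infty)$, integration by parts and Young's inequality give
\begin{equation}\label{oned}
\int\eta^4\big(|D_y\phi|^2+|N|^2\big)\,\d y\lesssim\int\big(\eta^4|B|^2+|\eta'|^4\big)\,\d y .
\end{equation}

\section{Behavior Near The Boundary}\label{third}

In this section we justify integration by parts at a Nahm pole, and show that a bound on $y|\phi|$ controls a solution up to the boundary, away from the knot. Results of this kind for closed three-manifolds are in \cite{T1}. We need local versions, and in one case the precise dependence on the bound.

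\subsection{The Linearized Operator}\label{linear}

Let $\L$ be the linearization of $\KW$, together with the gauge condition $D_\mu a_\mu+[\phi_\mu,\varphi_\mu]$. It acts on eight adjoint-valued functions. At a solution,
\begin{equation}\label{zeromode}
\L\xi_a=0,
\end{equation}
by translation invariance and the second equation in (\ref{secondorder}). At any configuration with $\phi_y=0$ there is a constant orthogonal matrix $I$, with $I^2=-1$, such that
\begin{equation}\label{pseudo}
\L^\dagger=-I\L I^{-1}.
\end{equation}
This is the pseudo skew-adjointness of \cite[section 3.4]{MW1}; the calculation there does not use the equations.

We use the following form of the ellipticity theorems of \cite{MW1,MW2}, due to Taubes \cite[Theorem II.1]{T3}. {\it Make $x^1$ periodic, and let $\mathbb H$ be the completion of the compactly supported fields in the norm $(\int|D\psi|^2+|[\phi,\psi]|^2)^{1/2}$. At either of the solutions (\ref{nahm}) and (\ref{model}), $\L:\mathbb H\to L^2$ is an isomorphism.}

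\begin{lemma}\label{coercive}
There are $\delta_0>0$ and $C$ with the following property. Let $w=y^\beta$ with $0\le\beta\le1$, or $w=y/(y+\eps)$ with $\eps>0$. If $\psi$ is supported in the set of $\delta_0$-good points of a configuration, and $w\psi/y\in L^2$, then
\begin{equation}\label{weighted}
\|w\psi/y\|_{L^2}\le C\|w\L\psi\|_{L^2}.
\end{equation}
In particular, letting $\eps\to0$, we have $\|\psi/y\|_{L^2}\le C\|\L\psi\|_{L^2}$ for any $\psi\in L^2$ with this support.
\end{lemma}

\begin{proof}
First consider a model and $\psi\in C_c^\infty(X)$. Decompose the isomorphism above into Fourier modes in $x^1$. Scale invariance extends it to every real nonzero frequency, with a uniform bound. So on $X$ the operator $\L$ has an inverse $G$, and $\|Gf/y\|\lesssim\|f\|$ by Hardy's inequality. By (\ref{pseudo}), $\L^\dagger$ has a similar inverse $G'$. If the frequencies of $f$ and $g$ are bounded away from zero, then $Gf,G'g\in L^2$, and integration by parts gives $\la Gf,g\ra=\la f,G'g\ra$. Frequency cutoffs commute with $y$, so this identity holds for all $f,g\in C_c^\infty$. It follows that $\|Gf\|\lesssim\|yf\|$. We have proved (\ref{weighted}) for $w=1$ and $w=y$. Interpolation gives $w=y^\beta$. For $w=y/(y+\eps)$, split $f=\L\psi$ into its parts in $y>\eps$ and $y<\eps$, and apply the two bounds for $G$ to the two parts.

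Next, for any $\eta>0$ there is a partition $\sum\chi_i^2=1$ with $\sum y^2|\nabla\chi_i|^2\lesssim\eta^2$, whose supports have bounded hyperbolic diameter. To construct it, divide $X$ into slabs of width $1/\eta$ in $\log y$, and divide each slab in $x$ into cubes of side $1/\eta$ times its largest value of $y$. Apply the model estimate to each $\chi_i\psi$ and sum the squares. The errors are $O(\eta+\delta_0)\|w\psi/y\|$, and are absorbed if $\eta$ and then $\delta_0$ are small. Finally, cutoffs with gradient $O(1/y)$ remove the assumption of compact support.
\end{proof}

\subsection{An Estimate On Vertical Lines}

\begin{lemma}\label{ode}
Suppose that on a vertical segment $0<y\le2h$ we have $y|\phi|\le M$, with $M\ge1$, and that $y\dd\to0$ as $y\to0$. Then, with a universal constant,
\[
\int_0^h\sigma^2\,\d y\lesssim M^4h^{-3}+M^2\int_0^{2h}|B|^2\,\d y .
\]
\end{lemma}

\begin{proof}
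Scale so that $h=1$. As in \cite{T1}, consider the traceless part $S^0$ of $S$. Since $\la\phi_a,N_b\ra=q\delta_{ab}$, eqn.\ (\ref{flow}) gives $|\partial_yS^0|\le2|\phi||B|$. Hardy's inequality $\int_0^2f^2\lesssim f(2)^2+\int_0^2y^2f'^2$ shows that $g=|B|+|S^0|$ obeys
\[
\Gamma^2:=\int_0^2g^2\,\d y\lesssim M^4+M^2\int_0^2|B|^2\,\d y .
\]
It remains to prove $\int_0^1\sigma^2\lesssim1+\Gamma^2$.

Let $u=|\phi|/\sqrt3$ and $v=yu-1$. On an initial interval where $y\dd\le1/10$, we have $q=u^3+O(u|S^0|)$. Hence $u'=-u^2+O(g)$ and $v'=-uv+O(yg)$. Since $v(0)=0$, this gives $|v|\lesssim y\int_0^yg$, and so
\begin{equation}\label{odeone}
\sigma\lesssim\frac{\dd}{y}\lesssim|S^0|+\frac{|v|}{y^2}\lesssim|S^0|+\frac1y\int_0^yg .
\end{equation}
On the same interval $y|S^0(y)|^2\lesssim\int_{y/2}^y(|S^0|^2+y^2|\partial_yS^0|^2)\lesssim\Gamma^2$. Thus $y\dd\lesssim y^{3/2}\Gamma$. By continuity the interval extends to $y_1=\min(1,c\Gamma^{-2/3})$, for a universal $c>0$. Then (\ref{odeone}) and Hardy's inequality give $\int_0^{y_1}\sigma^2\lesssim\Gamma^2$.

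For $y>y_1$, use $|N|^2=\frac13|\phi|^4-\frac12|S^0|^2$ to get $\sigma^2\lesssim y^{-4}+|N|^2+|S^0|^2$. By (\ref{oned}), the integral of this over $(y_1,1)$ is $\lesssim y_1^{-3}+\Gamma^2\lesssim1+\Gamma^2$.
\end{proof}

\subsection{The Boundary Terms}

\begin{lemma}\label{parts}
Suppose that a solution has a Nahm pole on $U$. For every smooth symmetric tensor $H^{ab}$ with compact support in $X\cup U$,
\begin{equation}\label{identity}
\int H^{ab}e_{ab}=-\int\partial_\mu H^{ab}\,j^\mu_{ab},
\end{equation}
and both integrals converge absolutely.
\end{lemma}

\begin{proof}
Points near $U$ are $\delta_0$-good. Apply Lemma \ref{coercive} to $\chi\xi_a$, for a cutoff $\chi$. By (\ref{zeromode}), $e^{1/2}/y$ is square integrable near each point of $U$. This gives the convergence.

To remove the boundary term, it is enough to show that $g(y)=\int h^{ab}\la y\phi_a,B_b\ra\,\d^3x$ is $o(y)$ for any test tensor $h$. We have $|D_y(y\phi)|=|\phi-yN+yB|\lesssim y(\sigma+|B|)$, and the Bianchi identity $D_yB_a=\epsilon_{abc}D_bE_c$. After an integration by parts in $x$,
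\[
|g|\lesssim\int e^{1/2}\,\d^3x,\qquad |g'|\lesssim\int\big(e^{1/2}+y(\sigma+e^{1/2})e^{1/2}\big)\,\d^3x,
\]
where the integrals are over the support of $h$. The first bound shows that $g\to0$ along a sequence $y\to0$. The second, with Cauchy-Schwarz and $e^{1/2}/y\in L^2$, then gives $g=O(y^{3/2})$.
\end{proof}

Take $H^{ab}=\chi\delta^{ab}$ and use (\ref{features}). We may subtract $2y^{-2}\delta_{ab}$ from $\Sigma_{ab}$ and integrate by parts once more in $x$. This gives
\begin{equation}\label{trace}
\int\chi e\lesssim\int\big(|\partial_y\chi||\phi||B|+|\nabla^2\chi|\,\sigma\big).
\end{equation}
We always take $\chi$ to be even in $y$, so that $\partial_y\chi=O(y)$ cancels the pole of $\phi$.

\begin{lemma}\label{nahmunique}
Suppose that $y|\phi|$ is bounded, that $\int_Xe<\infty$, and that there is a Nahm pole on $\R^3\setminus\{0\}$. Then $\Psi=\Psi_\emptyset$.
\end{lemma}

\begin{proof}
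Lemma \ref{ode} with $h\to\infty$ gives $\int\sigma^2\lesssim\int e$. In (\ref{trace}), let $\chi$ cut off near $|p|=1/R$ and $|p|=R$. The right side is bounded by a multiple of the $L^2$ norms of $B$ and $\sigma$ on the two transition shells, which tend to zero. So $e=0$, and then $\sigma=0$.
\end{proof}

\subsection{Local Bounds}

\begin{prop}\label{local}
Let $V_R$ be the half-ball of radius $R$ about a boundary point. Suppose that $y|\phi|\le M$ on $V_{2R}$, with a Nahm pole on its flat boundary. Then
\[
\int_{V_R}\big(e+\sigma^2+R^2e/y^2\big)\le C(M),
\]
and all points of $V_R$ with $y<c(M,\delta)R$ are $\delta$-good. Moreover, a Nahm pole on $U$ persists under limits in which $y|\phi|$ is uniformly bounded near each point of $U$.
\end{prop}

\begin{proof}
Scale so that $R=1$. Take $\chi=\theta(x)^4\eta(y)$ in (\ref{trace}), where $\eta=1$ for $y<h/2$, $\eta=0$ for $y>h$, and $h$ is small and fixed. Where $y\ge h/2$, interior estimates bound everything in terms of $M$. By Cauchy-Schwarz and Lemma \ref{ode},
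\[
\int\chi e\le C(M)+C\Big(\int_{y<h}\theta^4\sigma^2\Big)^{1/2}\le C(M)\Big(1+\int\chi e\Big)^{1/2}.
\]
This bounds the integrals of $e$ and $\sigma^2$ over $V_{3/2}$. The last assertion follows by Fatou's lemma.

Suppose that there were solutions with points $p_i\in V_1$ that are not $\delta$-good, and $y(p_i)\to0$. Rescaling about $p_i$ gives a limit to which Lemma \ref{nahmunique} applies. The limit is a model, a contradiction. Knowing that points with $y<c(M,\delta_0)$ are $\delta_0$-good, we apply Lemma \ref{coercive} to a cutoff of $\xi_a$, and this bounds $\int e/y^2$.
\end{proof}

We now introduce the boxes mentioned in the introduction. Given $K$, choose points $c_Q\in\bar X\setminus K$, with $\rho_Q=\rho(c_Q)$, such that the balls $B(c_Q,\rho_Q/100)$ cover $\bar X\setminus K$ and the balls $B(c_Q,\rho_Q/1000)$ are disjoint. Put
\[
Q=B(c_Q,\rho_Q/100)\cap X,\qquad Q^*=B(c_Q,\rho_Q/2)\cap X .
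\]
The sets $Q^*$ have bounded overlap. The {\it level} of $Q$ is the number $s\in2^{\Z}$ with $s\le\rho_Q<2s$. Because $K$ is one-dimensional,
\begin{equation}\label{count}
\text{a ball of radius $R\ge s$ meets at most $CR/s$ boxes of level $s$.}
\end{equation}
For a solution with a Nahm pole off $K$, Proposition \ref{local} and interior estimates give
\begin{equation}\label{boxbound}
y|\phi|\le M\ \text{on }Q^*\quad\Longrightarrow\quad\int_Q\big(e+\sigma^2+\rho^2e/y^2\big)\le C(M).
\end{equation}

\section{Uniqueness Theorems For The Model Solutions}\label{fourth}

In this section the knot is the $x^1$-axis $\ell$. We prove two uniqueness theorems, with hypotheses chosen to match the limits that will arise in section \ref{fifth}.

\subsection{Solutions Invariant Along The Knot}

Uniqueness theorems for invariant solutions were proved by He and Mazzeo \cite{HM1} and by Taubes \cite{T2}. We need one that does not assume $y|\phi|$ to be bounded. The proof uses the holomorphic structure and the ``small section'' of \cite{W,GW}.

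\begin{prop}\label{static}
There is $\delta_1\in(0,\delta_0]$ with the following property. Let $\Psi$ be a solution with $\xi_1=0$ and a Nahm pole off $\ell$. Suppose that all points with $\rho$ small enough are $\delta_1$-good, and that
\begin{equation}\label{growth}
\int_{\rho<R}\dd\ \d^2z\,\d y=o(R^3),\qquad R\to\infty .
\end{equation}
Then $\Psi$ is $\Psi_\emptyset$ or $\Psi_\ell$.
\end{prop}

\begin{proof}
Choose a gauge with $A_1=0$ and all fields independent of $x^1$, and work on $\C\times(0,\infty)$ in the two-dimensional representation of $SU(2)$. The equations say that
\[
\D_1=D_2+iD_3,\qquad \D_2=D_y-i\phi_1,\qquad \Phi=\phi_2-i\phi_3
\]
commute, and that $D_y\phi_1=B_1-N_1$. Call a section holomorphic if $\D_1$ and $\D_2$ annihilate it. These are the sections of a holomorphic bundle over $\C$, and $\Phi$ is a holomorphic endomorphism of that bundle.

For a nonzero section $s$, define a unit vector $m_s$ in the adjoint bundle by $\la v,m_s\ra=\la2ivs,s\ra/|s|^2$. If $\D_2s=0$, then
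\begin{equation}\label{riccati}
\partial_y\log|s|^2=\la\phi_1,m_s\ra,\qquad D_ym_s=\phi_1-\la\phi_1,m_s\ra m_s .
\end{equation}
If $s$ is holomorphic, then $(D_2^2+D_3^2+D_y^2)s=-iN_1s-\phi_1^2s$. With $\Delta=\partial_2^2+\partial_3^2+\partial_y^2$, this gives
\begin{equation}\label{bochner}
\Delta\log|s|^2=-\la N_1,m_s\ra+|D_2m_s|^2+|D_ym_s|^2,\qquad |D_3m_s|=|D_2m_s| .
\end{equation}

{\it Step 1: $\Phi$ is nilpotent.} The function $|\det\Phi|^{1/2}$ is independent of $y$ and subharmonic in $z$, and it is $\lesssim\dd+1/y$. Average it over $|z-z_0|<R$, $R<y<2R$. By (\ref{growth}), it vanishes. Because of the Nahm pole, $\Phi\ne0$ for $z\neq0$. Let $k$ be a nowhere zero holomorphic section with $\Phi k=0$. Then $\Phi s=P\,(s\wedge k)\,k$ for all $s$, where $P(z)$ is entire and can vanish only at $0$. Nilpotence means that $\phi_2$ and $\phi_3$ are orthogonal and have the same length $\lambda$. This length is a constant multiple of $|P||k|^2$, and $N_1=\lambda^2n$ with $n=-m_k$.

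{\it Step 2: the small section.} Fix a small $\eta>0$. The models with $\xi_1=0$ are $\Psi_\emptyset$ and the $\Psi_{\ell'}$ with $\ell'$ parallel to $\ell$. The set of models is compact. So if $\delta_1$ is small, every $\delta_1$-good point of $\Psi$ is $\eta$-good with respect to one of these. For these models $y|\phi_1|\ge1$ and $\hat\phi=\phi_1/|\phi_1|$ is parallel. Hence every point of $\C$, including $0$, lies in a disc $U$ such that
\[
y|\phi_1|\ge\tfrac12,\qquad y|D_y\hat\phi|\lesssim\eta\qquad\text{on }U\times(0,y_0],
\]
for some $y_0>0$.

For $y_1<y_0$, take a unit section $s$ over $U\times\{y_1\}$ with $m_s=\hat\phi$, and extend it by $\D_2s=0$. By (\ref{riccati}), the angle $\vartheta$ between $m_s$ and $\hat\phi$ obeys $y\,\partial_y\vartheta\le-\frac12\sin\vartheta+C\eta$. So $\vartheta\lesssim\eta$ and $|s|^2\ge(y/y_1)^{1/4}$ for $y_1\le y\le y_0$. The wedge product of two solutions of $\D_2s=0$ is independent of $y$. It follows that, as $y_1\to0$, the lines spanned by $s$ converge uniformly over $U$ at each fixed height. The limit is a continuous line subbundle over $\C$.

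This subbundle is holomorphic. Indeed $s\wedge\D_1s$ is independent of $y$, and at height $y_1$ it is $O(y_1e^{1/2})$. Away from $z=0$, $e$ is integrable, so $s\wedge\D_1s\to0$ in $L^2_{\rm loc}$ along a sequence $y_1\to0$. Since $|s|\ge1$, the limit is holomorphic for $z\ne0$, and by continuity also at $0$. From now on $s$ is a nowhere zero holomorphic section of this subbundle, and $m=m_s$. As $y\to0$, both $m$ and $n$ approach $\hat\phi$, locally uniformly in $z\ne0$. In particular $s\wedge k\ne0$ for $z\ne0$.

{\it Step 3: the charge.} The order of $s\wedge\Phi s=P(s\wedge k)^2$ at $0$ is its winding number on any circle about $0$. At a small height $y$, compare $\Psi$ with the nearby invariant model. Use the circle of radius $y$ or $3y$, whichever lies at distance at least $y$ from the zero of $\Phi$ in that model. Over the whole disc, the line spanned by $s$ is close to an eigenline of the model $\phi_1$. By (\ref{nahm}) and (\ref{model}), the winding number is $0$ or $1$. Therefore $s\wedge k$ has no zero, and $P$ has at most a simple zero.

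{\it Step 4: the maximum principle.} We claim that a subharmonic function $u\ge0$ vanishes if it tends to $0$ as $y\to0$, locally uniformly in $z\ne0$, and obeys
\begin{equation}\label{pl}
u(z,y)\lesssim\int_0^y(\dd+1/\rho)\,\d y' .
\end{equation}
Its mean over $\rho<R$ is $\lesssim1+R^{-2}\int_{\rho<R}\dd$. This is $o(R)$ as $R\to\infty$. It is $O(1)$ as $R\to0$, by (\ref{boxbound}) and $\dd^4\le\sigma^2$. Extended by zero to $y<0$, the function $u$ is subharmonic off the origin. So it is bounded near the origin and $o(\rho)$ at infinity. The Phragm\'en-Lindel\"of principle for a half-space proves the claim.

Apply this to
\[
f=\log\frac{|s|^2|k|^2}{|s\wedge k|^2}=-\log\frac{1+\la m,n\ra}{2}\ge0 .
\]
By (\ref{bochner}), $\Delta f$ is $\lambda^2(1-\la m,n\ra)$ plus a sum of squares. By (\ref{riccati}), $\partial_yf\le|\phi_1|-\la\phi_1,n\ra$. Both $|\phi_1|$ and $\la\phi_1,n\ra$ equal $1/y+O(\dd)$: this is clear when $y\dd$ is small, and otherwise $|\phi|+1/y\lesssim\dd$. So (\ref{pl}) holds, and $f=0$. Hence $m=n$, $Dn=0$, and $\phi_1$ is a multiple of $n$.

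Now (\ref{bochner}) gives $\Delta\log|k|^2=\lambda^2$. Let $\lambda_0=1/y$ if $P(0)\ne0$, and $\lambda_0=|z|/\rho y$ otherwise. Then $v=\log(\lambda/\lambda_0)$ is smooth and $\Delta v=\lambda^2-\lambda_0^2$, so $|v|$ is subharmonic. It tends to zero at the boundary away from the origin. It obeys (\ref{pl}), since $\partial_y\log\lambda=-\la\phi_1,n\ra$. Thus $\lambda=\lambda_0$. In the frame $n,\phi_2/\lambda,\phi_3/\lambda$, the equations $[\D_1,\Phi]=[\D_2,\Phi]=0$ determine $A$ and $\phi_1$ from $\lambda$. So $\Psi$ is gauge equivalent to the model off $z=0$. The gauge transformation intertwines smooth connections, and therefore extends across $z=0$.
\end{proof}

\subsection{Solutions With Finite Energy Along The Knot}\label{finite}

\begin{prop}\label{liouville}
Let $\Psi$ be a solution with $y|\phi|$ bounded, a Nahm pole off $\ell$, and $\xi_1\in L^2(X)$. Suppose that each point of $\ell\setminus\{0\}$ has a neighborhood in which all points of $X$ are $\delta_1$-good. Then $\Psi$ is $\Psi_\emptyset$ or $\Psi_\ell$.
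\end{prop}

\begin{proof}
By Lemma \ref{coercive} and (\ref{zeromode}), $\xi_1/y$ is square integrable near each point of $\ell\setminus\{0\}$. Let $\chi$ have compact support in $\bar X\setminus\{0\}$. Use (\ref{identity}) with $H=\chi\,\partial_1\otimes\partial_1$, cut off in the region $\eps<\rho<2\eps$. By (\ref{features}), the cutoff contributes $\lesssim\eps^{-1}\int_{\rho<2\eps}\chi|\xi_1|/y=O(\eps^{1/2})$. Hence
\begin{equation}\label{straight}
\int\chi|\xi_1|^2\lesssim\int|\nabla\chi|\,|\xi_1|/y .
\end{equation}

Let $Z_R$ be the shell $R<|p|<2R$. Split a box $Q$ at the height $\theta\rho_Q$. Cauchy-Schwarz and (\ref{boxbound}) give
\[
\int_{Q\cap Z_R}|\xi_1|/y\lesssim\rho_Q\big(\theta^{1/2}+\theta^{-1/2}\|\xi_1\|_{L^2(Q\cap Z_R)}\big).
\]
The best choice of $\theta$ makes this $\lesssim\rho_Q\|\xi_1\|^{1/2}_{L^2(Q\cap Z_R)}$. By (\ref{count}) and H\"older's inequality, the boxes of level $s$ contribute $\lesssim s(R/s)^{3/4}\|\xi_1\|^{1/2}_{L^2(Z_R)}$. Summing over $s\lesssim R$,
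\begin{equation}\label{shell}
R^{-1}\int_{Z_R}|\xi_1|/y\lesssim\|\xi_1\|_{L^2(Z_R)}^{1/2}.
\end{equation}
This tends to zero as $R\to0$ and as $R\to\infty$. So (\ref{straight}) gives $\xi_1=0$. By (\ref{boxbound}), the integral in (\ref{growth}) is $O(R^2)$, and Proposition \ref{static} applies.
\end{proof}

\section{The A Priori Bound}\label{fifth}

\subsection{Overview}

Let $K$ be one of the links $K_\tau$, and let $\Psi\in\M(K)$. Unless we say otherwise, constants in this section depend on the isotopy but not on $\tau$, on $\Psi$, or on the instanton number.

Fix $\delta=\delta_1/2$. Call a box $Q$ {\it tame} if all points of $Q^*$ are $\delta$-good, and {\it wild} otherwise. By property (b), the set $W$ of wild boxes is finite. Let $n_*$ be the largest number of wild boxes of one level. We measure the size of the solution in a box by
\begin{equation}
e_Q=\int_Qe,\qquad b_Q=1+\sup_Qy^2|\phi|^2+e_Q+\|\sigma\|_{L^2(Q)} .
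\end{equation}
These numbers are finite and scale invariant. By (\ref{boxbound}), $b_Q\le C$ for tame boxes. We will bound the remaining $b_Q$, and then $\int|\xi_T|^2$, in terms of $n_*$. Comparing the two bounds will show that $n_*\le C$.

\subsection{The Size Of The Solution In The Wild Boxes}

Let $\tilde\rho$ be a smooth function comparable to $\rho$ and even in $y$, with $|\nabla^j\tilde\rho|\lesssim\rho^{1-j}$. We use two kinds of weight,
\begin{equation}\label{weights}
w=\Big(\frac{s\tilde\rho}{s^2+\tilde\rho^2}\Big)^\alpha\quad(s>0),\qquad\text{and}\qquad w=\Big(\frac{\tilde\rho}{1+|p|^2}\Big)^\alpha,
\end{equation}
and write $w_Q=w(c_Q)$.

\begin{prop}\label{wildprop}
There is $\alpha\in(0,1/4]$ such that, for all of these weights,
\begin{equation}\label{wildsum}
\sum_{Q\in W}w_Qb_Q\le C\sum_{Q\in W}w_Q .
\end{equation}
\end{prop}

\begin{proof}
We prove two inequalities, with constants independent of $\alpha\le1/4$.

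The first bounds $b_Q$ by the energy. Fix $p=(x,y)$ and put $y_j=2^jy$. Let $m_j$ be the mean of $|\phi|$ over the ball of radius $y_j/2$ about $(x,y_j)$. Then $|\phi(p)|\le m_0$ by subharmonicity, and $m_j\to0$ by property (a). Let $U_j$ be the cylinder $|x'-x|<y_j$, $y_j/4<y'<4y_j$. Horizontal derivatives of $|\phi|$ are bounded by $e^{1/2}$, and vertical ones are controlled by (\ref{oned}). So the Poincar\'e inequality gives $|m_j-m_{j+1}|\lesssim y_j^{-1}(1+\int_{U_j}e)^{1/2}$. Summing and using Cauchy-Schwarz,
\[
y^2|\phi(p)|^2\lesssim1+\sum_{j\ge0}2^{-3j/2}\int_{U_j}e .
\]
On $U_j$, the function $\rho$ is comparable to $\max(\rho(p),y_j)$. Also
\[
\|\sigma\|_{L^2(Q)}\lesssim1+\sup_{Q^*}y^2|\phi|^2+\int_{Q^*}e .
\]
This is immediate if $c_Q$ has height at least $\rho_Q/20$, and otherwise it follows from Lemma \ref{ode}. Together these give
\begin{equation}\label{hardy}
b_Q\lesssim1+\sum_{Q'}\Big(\frac{\rho_Q}{\rho_{Q'}}\Big)^{3/2}e_{Q'},
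\end{equation}
where the sum is over boxes with $\rho_Q+|c_Q-c_{Q'}|\le C\rho_{Q'}$.

For fixed $Q$ there are boundedly many such $Q'$ of each level, so the tame $Q'$ contribute $O(1)$. For fixed $Q'$, by (\ref{count}), there are $\lesssim\rho_{Q'}/t$ such $Q$ of level $t$. They obey $w_Q\lesssim(\rho_{Q'}/t)^\alpha w_{Q'}$. Since $3/2-1-\alpha\ge1/4$, we can multiply (\ref{hardy}) by $w_Q$ and sum, to get
\begin{equation}\label{first}
\sum_Ww_Qb_Q\lesssim\sum_Ww_Q+\sum_Ww_Qe_Q .
\end{equation}

The second inequality comes from (\ref{trace}). Choose $0\le\zeta\le1$, even in $y$, equal to $1$ on the wild boxes and supported in their doubles, with $|\nabla^j\zeta|\lesssim\rho^{-j}$. Take $\chi=w\zeta$. For $j=1,2$ we have $|\nabla^jw|\lesssim\alpha w\rho^{-j}$. By evenness, $|\partial_yw|\lesssim\alpha wy/\rho^2$ and $|\partial_y\zeta|\lesssim y/\rho^2$. On any box,
\[
\rho_Q^{-2}\int_Q\big(y|\phi||B|+\sigma\big)\lesssim b_Q .
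\]
On a wild box $\zeta$ is constant, so such a box contributes $\lesssim\alpha w_Qb_Q$ to the right side of (\ref{trace}). The rest of the support of $\zeta$ is covered by tame boxes, boundedly many near each wild one. Each of them contributes $\lesssim w_Q$. Hence
\begin{equation}\label{secondineq}
\sum_Ww_Qe_Q\lesssim\alpha\sum_Ww_Qb_Q+\sum_Ww_Q .
\end{equation}
All sums are finite. For small $\alpha$, (\ref{first}) and (\ref{secondineq}) give (\ref{wildsum}).
\end{proof}

From now on $\alpha$ is fixed. With the first kind of weight, the right side of (\ref{wildsum}) is bounded by a geometric series over the levels. So for every $s>0$,
\begin{equation}\label{linearbound}
\sum_{Q\in W}\min\Big(\frac{\rho_Q}{s},\frac{s}{\rho_Q}\Big)^\alpha b_Q\le Cn_* .
\end{equation}
The second weight gives a bound that is sublinear in $n_*$. Order the wild boxes of level $t$ by their distance from the origin. By (\ref{count}), the $j$th one has $1+|c_Q|\gtrsim jt$. So its weight is $\lesssim\min(t,1/t,1/j)^\alpha\le\min(t,1/t)^{\alpha/2}j^{-\alpha/2}$, and $\sum_Ww_Q\lesssim n_*^{1-\alpha/2}$. On a fixed bounded set $\Omega\subset\bar X$ we have $\rho_Q^2\lesssim w_Q$. The sum of $\rho_Q^2$ over all boxes meeting $\Omega$ is bounded, again by (\ref{count}). Including the tame boxes, we therefore have
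\begin{equation}\label{sublinear}
\sum_{Q\cap\Omega\ne\emptyset}\rho_Q^2\,b_Q\le C\big(1+n_*^{1-\alpha/2}\big).
\end{equation}

\subsection{The Energy Along The Knot}

\begin{prop}\label{tangential}
$\displaystyle\int_X|\xi_T|^2\le C\big(1+n_*^{1-\alpha/2}\big)$.
\end{prop}

\begin{proof}
Suppose first that $K$ is closed. Choose $u\in C_c^\infty(\R^3)$ equal to $\frac12(|x|^2-r^2)$ near $K$. Let $\eta(y)$ be $1$ for $y<1$ and $0$ for $y>2$, and put $H=\eta\nabla^2u$. Let $\Omega$ be a bounded set outside which $H=T\otimes T$. By (\ref{hessian}), in a fixed tube about $K$ the tensor $H$ is $T\otimes T$ times a function between $1/2$ and $2$.

Let $\zeta$ be a function of $\rho/\eps$ that vanishes for $\rho<\eps$ and equals $1$ for $\rho>2\eps$. Apply (\ref{identity}) to $\zeta H$. By the last identity in (\ref{features}), and one more integration by parts in $x$,
\begin{equation}\label{morawetz}
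\int\zeta H^{ab}e_{ab}=-\int\partial_\mu\zeta\,H^{ab}j^\mu_{ab}-\int\zeta\eta'u_{ab}\,j^y_{ab}+\frac12\int\partial_c(\zeta\eta u_{abc})\big(\Sigma_{ab}-2y^{-2}\delta_{ab}\big).
\end{equation}
Since $\int_Q\sigma\lesssim\rho_Q^2b_Q$, the terms on the right in which $\zeta$ is not differentiated are bounded by a multiple of (\ref{sublinear}). So is the integral of $e$ over the part of $\Omega$ outside the tube. It remains to show that the terms containing $\nabla\zeta$ are bounded by a constant independent of $\Psi$, once $\eps$ is small enough. How small may depend on $\Psi$.

All boxes in some neighborhood of $K$ are tame, so $b_Q\le C$ there. The shell $\eps<\rho<2\eps$ meets $\lesssim1/\eps$ boxes. The contribution of $\nabla\zeta$ to the last integral is thus $\lesssim\eps^{-1}\cdot\eps^{-1}\cdot\eps^2=1$.

For the first integral we need to estimate $\xi_T$. By (\ref{zeromode}), $|\L\xi_T|\lesssim e^{1/2}$. Let $\chi$ be a cutoff supported in the tame neighborhood and equal to $1$ near $K$. Since $\xi_T\in L^2$, Lemma \ref{coercive} applies with $w=y/(y+\eps)$. It gives
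\[
\Big\|\frac{\chi\xi_T}{y+\eps}\Big\|_{L^2}^2\lesssim\sum_{s\in2^\Z}\frac1s\min\Big(1,\frac s\eps\Big)^2+\big\||\nabla\chi|\,\xi_T\big\|^2_{L^2}\lesssim\frac1\eps
\]
for small $\eps$, because the term containing $\nabla\chi$ does not depend on $\eps$. So the $L^2$ norm of $\xi_T$ on $\rho<4\eps$ is $\lesssim\eps^{1/2}$. Now apply the lemma to $\xi_T$ cut off to $\eps/2<\rho<4\eps$. In this region $\int e\lesssim1/\eps$, and we get
\[
\|\xi_T/y\|_{L^2(\eps<\rho<2\eps)}\lesssim\eps^{-1}\eps^{1/2}+\eps^{-1/2}\lesssim\eps^{-1/2}.
\]
By (\ref{features}), $|H^{ab}j^\mu_{ab}|\lesssim|\xi_T|/y$ on the shell, whose volume is $\lesssim\eps^3$. So the first integral is $\lesssim\eps^{-1}\eps^{3/2}\eps^{-1/2}=1$, as required.

If $K$ is long, take $u\in C_c^\infty(\R^3)$ equal to $\frac12(|x|^2-r^2-(x^1)^2)$ near $K$. This is possible because that function vanishes near the straight ends. Put $H=\partial_1\otimes\partial_1+\eta\nabla^2u$, and insert a further cutoff on a large shell $Z_R$. The argument on $\Omega$ is unchanged. Outside $\Omega$ we have $H=\partial_1\otimes\partial_1$, and as in section \ref{finite}, $\nabla\zeta$ contributes nothing there in the limit $\eps\to0$. By (\ref{shell}), the further cutoff then contributes nothing in the limit $R\to\infty$.
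\end{proof}

\subsection{Counting The Wild Boxes}

\begin{prop}\label{apriori}
We have $n_*\le C$. Consequently $y|\phi|\le C$ and $\int_X|\xi_T|^2\le C$. If $K$ is closed, then also $\int_{\rho>1}e\le C$.
\end{prop}

\begin{proof}
Suppose that $n_*\to\infty$ along a sequence of solutions. For each of them let $s$ be a level with $n_*$ wild boxes. For a box $Q$ of level $s$, put $\omega_Q(p)=(1+|p-c_Q|/s)^{-5/4}$. By (\ref{count}), $\sum_Q\omega_Q\le C$ everywhere. Define
\[
F_1(Q)=\sum_{Q'\in W}\omega_Q(c_{Q'})\min\Big(\frac{\rho_{Q'}}{s},\frac{s}{\rho_{Q'}}\Big)^\alpha b_{Q'},\qquad F_2(Q)=\int\omega_Q|\xi_T|^2 .
\]
By (\ref{linearbound}) and Proposition \ref{tangential}, $\sum_QF_1\le Cn_*$ and $\sum_QF_2\le Cn_*^{1-\alpha/2}$. Only $O(\sqrt{n_*})$ boxes of level $s$ have $|c_Q|\le s\sqrt{n_*}$. So there is a wild box $Q$ of level $s$ with
\begin{equation}\label{typical}
F_1(Q)\le C,\qquad F_2(Q)\le Cn_*^{-\alpha/2},\qquad |c_Q|\ge s\sqrt{n_*}.
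\end{equation}

Move the origin to a point of $K$ nearest to $c_Q$, and rescale so that $s=1$. After a rotation, the links converge to the $x^1$-axis $\ell$, and $T$ converges to $\partial_1$ locally uniformly. This is clear if the original $s$ tends to zero. Otherwise $K$ is long, and the last condition in (\ref{typical}) sends its curved part to infinity.

The bound on $F_1$ bounds $b_{Q'}$ for all boxes that meet a given compact subset of $\bar X\setminus\ell$. So the rescaled solutions converge to a solution $\Psi_\infty$. It has a Nahm pole off $\ell$ by Proposition \ref{local}, and the bound on $F_2$ shows that it has $\xi_1=0$. We check the other two hypotheses of Proposition \ref{static}.

First consider large scales. For boxes of level $R\ge1$ within distance $O(R)$ of the origin, the bound on $F_1$ gives $b_{Q'}\lesssim R^{5/4+\alpha}\le R^{3/2}$. Since $\dd^2\le\sigma$, the $L^4$ norm of $\dd$ on $\{|x^1|<R<\rho<2R\}$ is $\lesssim R^{3/4}$. This bound passes to the limit. By H\"older's inequality and invariance in $x^1$, the integral of $\dd$ over the three-dimensional region $R<\rho<2R$ is $\lesssim R^{11/4}$.

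Next consider small scales. Since $b_{Q'}\ge1$, the bound on $F_1$ allows only $O(t^{-\alpha})$ wild boxes of level $t<1$ within distance $10$ of the origin. A segment $\{(x^1,z,y):|x^1|\le1\}$ at distance $t$ from $\ell$ cannot be covered by fewer than $c/t$ boxes. So if $t$ is below a fixed constant, then far along the sequence the segment meets a tame box. It therefore contains a point that is $2\delta$-good for $\Psi_\infty$. By invariance in $x^1$, all of its points are. Thus all points near $\ell$ are $\delta_1$-good for $\Psi_\infty$. By (\ref{boxbound}), $\dd$ is then integrable near $\ell$, and (\ref{growth}) holds.

Proposition \ref{static} now shows that $\Psi_\infty$ is a model. But $Q^*$ contains a point that is not $\delta$-good. In the rescaled picture these points stay in a compact subset of $\bar X\setminus\ell$. By Proposition \ref{local} their heights are bounded below, so they stay in a compact subset of $X$. This contradicts convergence to a model, and proves that $n_*\le C$.

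Taking $s=\rho_Q$ in (\ref{linearbound}) now gives $b_Q\le C$ for every box, and Proposition \ref{tangential} bounds $\int|\xi_T|^2$. If $K$ is closed, apply (\ref{trace}) with $\chi=1$ on $1<\rho<R$, supported in $1/2<\rho<2R$. The derivatives of $\chi$ are supported in boundedly many boxes, and this gives the last assertion.
\end{proof}

\subsection{Absence Of Bubbling}

It remains to show that nothing is lost at the boundary, along the knot, or at infinity.

\begin{prop}\label{uniform}
Property (b) holds uniformly. That is, let $\Psi_i\in\M(K_{\tau_i})$, and rescale about points $p_i$ that tend to the ideal boundary. If the rescaled links converge to a line $\ell$, the rescaled solutions converge to $\Psi_\ell$. If they converge to a point or to the empty set, the solutions converge to $\Psi_\emptyset$.
\end{prop}

\begin{proof}
By Propositions \ref{apriori} and \ref{local} there is a limit, with $y|\phi|$ bounded and a Nahm pole off the limit of the links. If that limit is empty, then $\int e<\infty$ by Proposition \ref{local} with $R\to\infty$. If it is a point, then the links are closed, and $\int e<\infty$ by Proposition \ref{apriori}. In both cases Lemma \ref{nahmunique} gives $\Psi_\emptyset$. If the limit is a line $\ell$, which we take as the $x^1$-axis, then $\xi_1\in L^2$ by Proposition \ref{apriori}. To use Proposition \ref{liouville} we still need good points near $\ell$.

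We claim that one compact set contains all the points that are not $\delta$-good, for all the solutions. If not, choose such points $p_i$ for solutions $\Psi_i$, tending to the ideal boundary. By property (b), we can choose $p_i$ so that its hyperbolic distance from $o$ is within $1$ of the largest possible for $\Psi_i$. Rescale about $p_i$. The images of $o$ converge to a point $p_\infty\in\R^3\cup\{\infty\}$. For the limit solution, all points outside a horoball based at $p_\infty$ are $\delta_1$-good. So if the links converge to a line, the hypotheses of Proposition \ref{liouville} hold, with $p_\infty$ as the only possible exceptional point. In every case the limit is a model. This contradicts the choice of $p_i$ and proves the claim.

For an arbitrary sequence $p_i$, the claim shows that every point is $\delta_1$-good for the limit. So when the links converge to $\ell$, the limit is $\Psi_\emptyset$ or $\Psi_\ell$. To distinguish them, note that $y^2|\phi|^2$ is $3$ for $\Psi_\emptyset$, while for $\Psi_\ell$ it is $4$ at points directly above $\ell$. Let $Y_R$ be the set of points of $K\times(0,\infty)$ with $y<1/R$, together with those with $|p|>R$ if $K$ is long. By what we have just proved, for some $R$ and all solutions, $y^2|\phi|^2$ is within $1/4$ of $3$ or of $4$ at each point of $Y_R$. Every component of $Y_R$ reaches the ideal boundary, where the value tends to $4$ by property (b). By continuity it is near $4$ throughout $Y_R$. If the links converge to a line, then $p_i$ stays at bounded hyperbolic distance from $Y_R$. So the limit is $\Psi_\ell$.
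\end{proof}

\section{Analytic Theory And The Count}\label{sixth}

We now set up the Fredholm problem, improve the convergence of section \ref{fifth} to convergence in norm, and define the count.

\subsection{The Fredholm Problem}\label{fredholm}

The infinitesimal action of the gauge group is given, up to sign, by $\d_\Psi u=(Du,[\phi,u])$. The gauge condition in $\L$ is $\d_\Psi^*\psi=0$.

\begin{lemma}\label{gauge}
For $\Psi\in\mathcal C_n$, the operator $\d_\Psi^*\d_\Psi:H^5\to H^3$ is an isomorphism, and $\L:H^4\to H^3$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
With $v=u/y$,
\[
\int y^{-2}\la u,\d_\Psi^*\d_\Psi u\ra=\int\big(|Dv|^2+|[\phi,v]|^2-y^{-2}|v|^2\big).
\]
For $\Psi_\ell$ we have $|[\phi,v]|^2\ge2(y^{-2}-\rho^{-2})|v|^2$. We also have $\int|Dv|^2\ge\int(\frac14y^{-2}+\rho^{-2})|v|^2$, by Kato's inequality and the fact that the positive function $y^{1/2}/\rho$ is annihilated by $\Delta+\frac14y^{-2}+\rho^{-2}$. So the right side is at least $\frac14\|u\|^2_{H^0}$. The same holds for $\Psi_\emptyset$. The partition of unity in Lemma \ref{coercive} transfers this to $\Psi_K$, with a smaller constant and up to a compact term. By the Lax-Milgram theorem and elliptic regularity, $\d^*_\Psi\d_\Psi$ is Fredholm of index zero at $\Psi_K$. Changing $\Psi$ within $\mathcal C_n$ is a compact perturbation, both of this operator and of $\L$. If $u$ is in the kernel, then $|u|$ is subharmonic and tends to zero at the ideal boundary, so $u=0$.

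For $\L$, we may assume that $\phi_y=0$. Consider $P_\beta=y^\beta I\L\,y^{1-\beta}$ on $L^2$, for $0\le\beta\le1$, with domain $\{f\in L^2:yDf\in L^2\}$. These operators are uniformly elliptic for the hyperbolic metric, and differ by constant matrices. By (\ref{pseudo}), $P_\beta^\dagger=P_{1-\beta}$. Lemma \ref{coercive}, applied outside a compact set, shows that each has closed range and a finite-dimensional kernel. So they are all Fredholm. They have the index of the self-adjoint operator $P_{1/2}$, which is zero. The case $\beta=0$ and elliptic regularity give the assertion.
\end{proof}

The usual slice construction \cite{DK} makes $\mathcal B_n=\mathcal C_n/\mathcal G_n$ a Hilbert manifold. The action is free, since a parallel gauge transformation that tends to $1$ is trivial. By Lemma \ref{gauge}, $\KW$ is a smooth Fredholm section of index zero of a Hilbert bundle over $\mathcal B_n$.

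Its determinant line bundle is orientable. Indeed, by scaling $\phi_y$ to zero and varying $\beta$, we identify it with the determinant line bundle of the real self-adjoint family $P_{1/2}$. Its first Stiefel-Whitney class on a loop is then the spectral flow modulo $2$. Spectral flow is a homomorphism to $\Z$ from $\pi_1(\mathcal B_n)=\pi_0(\mathcal G_n)=\pi_4(SO(3))=\Z/2$, so it vanishes.

To treat an isotopy, we identify the spaces for different $\tau$. Choose compactly supported diffeomorphisms $h_\tau$ of $\R^3$ that take $K_0$ to $K_\tau$ and map small normal discs isometrically. Choose also maps $\R^3\to SO(3)$, trivial outside a compact set, which near $K_0$ take $T$ and $\nu$ to their images. Extend both families to $X$, independently of $y$ for small $y$ and trivially for $y\ge1$. They define bundle isomorphisms over $X_0$, which extend across $r=0$ because they respect the rotations used there. Since they start at the identity, they extend over $X$.

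All their derivatives are bounded in the hyperbolic metric, so they preserve the spaces $H^k$. The pulled back metrics and reference configurations depend smoothly on $\tau$, in the sense of uniform bounds on all hyperbolic derivatives. The $\tau$-derivatives of the pulled back error obey (\ref{error}), by the same calculation. We thus get a smooth Fredholm section of index one over a manifold that fibers over $[0,1]$. Its zero set, summed over $n$, is the space in Theorem \ref{main1}, and this defines the topology of that space.

\subsection{Convergence In Norm}

We complete the proof of Theorem \ref{main1}. Let $\Psi_i\in\M(K_{\tau_i})$. By Proposition \ref{apriori} we may assume that $\tau_i$ converges, and that $\Psi_i$ converges to a solution $\Psi_\infty$ on compact sets. The estimates below are uniform in $\tau$, so we omit it. Let $\Omega_R$ be the hyperbolic ball of radius $R$ about $o$.

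Cover a neighborhood of the ideal boundary by unit hyperbolic balls $U_j$ with bounded overlap, such that the concentric balls of radius $1/4$ still cover. For a solution $\Psi$, put
\[
\gamma_j=\inf_g\|g\Psi-\Psi_K\|_{H^4(U_j)},\qquad\Gamma(R)=\sum_{U_j\not\subset\Omega_R}\gamma_j^2,
\]
where $g$ runs over bundle isomorphisms on $U_j$. For each $\Psi_i$ the sum is finite. By Proposition \ref{uniform}, $\gamma_j\to0$ at the ideal boundary, uniformly in $i$. We will show that $\Gamma(R)\to0$ uniformly as well.

The local gauges are almost unique. For a model, the matrix $y\phi$ has a bounded inverse on a definite fraction of any hyperbolic ball of fixed radius. The same is true of $\Psi_K$ near the ideal boundary. Suppose that $g$ takes $\Psi_K+\psi_1$ to $\Psi_K+\psi_2$ on such a ball, with $\psi_1,\psi_2$ small. Then $\psi_1$ and $\psi_2$ control both $Dg$ and $(g-1)\phi$. The Poincar\'e inequality and differentiation give
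\begin{equation}\label{rigid}
\|g-1\|_{H^5}\lesssim\|\psi_1\|_{H^4}+\|\psi_2\|_{H^4},\qquad\text{and likewise}\qquad\|u\|_{H^5}\lesssim\|\d_{\Psi_K}u\|_{H^4}.
\end{equation}
So we can choose nearly optimal gauges on the $U_j$, average them as matrices with a partition of unity, and project back to $SO(3)$. This gives one gauge, outside a fixed compact set, in which $\psi=\Psi-\Psi_K$ obeys
\begin{equation}\label{patch}
\|\psi\|_{H^4(U_j)}\lesssim\sum_{U_l\cap U_j\ne\emptyset}\gamma_l .
\end{equation}

Let $\zeta$ vanish on $\Omega_R$ and equal $1$ outside $\Omega_{R+1}$. Below, $\eps(R)$ denotes quantities that tend to zero as $R\to\infty$, uniformly in $i$. Let $\L'$ be the linearization of $\KW$ at $\Psi_K$, without the gauge condition. The equation for $\Psi$ says that $\L'\psi+\KW(\Psi_K)$ is quadratic in $\psi$. So by (\ref{patch}),
\[
\|\L'(\zeta\psi)\|^2_{H^3}\le\eps(R)\big(1+\Gamma(R-10)\big)+C\big(\Gamma(R-10)-\Gamma(R+10)\big).
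\]
Regard $\zeta\psi$ as a perturbation of $\Psi_K$ for one fixed value of $n$. By Lemma \ref{gauge}, write $\zeta\psi=\psi'+\d_{\Psi_K}u$ with $\d^*_{\Psi_K}\psi'=0$. Gauge covariance gives $\L'\d_{\Psi_K}u=[\KW(\Psi_K),u]$, which depends compactly on $\zeta\psi$. Since $\L$ is Fredholm, $\|\psi'\|_{H^4}$ is bounded by a multiple of $\|\L'(\zeta\psi)\|_{H^3}$ plus the norm of a compact operator applied to $\zeta\psi$. On fields supported outside $\Omega_R$, a compact operator has norm $\eps(R)$. So $\|\psi'\|_{H^4}^2$ obeys a bound of the form just displayed.

On a ball where $\zeta=1$, we have
\[
\gamma_j\lesssim\|\psi'\|_{H^4(U_j)}+\|\psi\|_{H^4(U_j)}^2 .
\]
This is trivial if the norm of $\psi'$ on $U_j$ exceeds that of $\psi$. Otherwise $\|u\|_{H^5(U_j)}\lesssim\|\psi\|_{H^4(U_j)}$ by (\ref{rigid}), and we apply the gauge transformation generated by $u$. Sum the squares over $j$ and absorb the small terms. For large $R$ we get
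\begin{equation}\label{tail}
\Gamma(R+10)\le\eps(R)+C\big(\Gamma(R-10)-\Gamma(R+10)\big).
\end{equation}

The difference on the right is a finite sum, and it converges as $i\to\infty$ to the same sum for $\Psi_\infty$. Using (\ref{tail}) for one value of $R$, we see that $\sum\gamma_j^2$ is uniformly bounded, and hence finite for $\Psi_\infty$. Using it again for large $R$, we see that $\limsup_i\Gamma(R)\to0$ as $R\to\infty$.

Finally, repeat the patching. For $\Psi_i$, use the local gauges of $\Psi_\infty$ on a slowly increasing sequence of compact sets, and its own local gauges elsewhere. Then $\psi_i\to\psi_\infty$ in $H^4$ near the ideal boundary. The patched gauges agree on a fixed large sphere for large $i$, so the instanton number is eventually constant, and the convergence extends over $X$. By (\ref{rigid}), these new representatives are related to the original $\Psi_i$ by elements of $\mathcal G_n$. This proves Theorem \ref{main1}. \qed

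\subsection{The Count}

We use the following standard form of degree theory; see \cite{CMS}, with trivial symmetry group. A smooth Fredholm section of index zero of a Hilbert bundle, with compact zero set and oriented determinant line, has an Euler number. It is the signed number of nearby zeros of a small transverse perturbation. It does not change under an oriented homotopy whose total zero set is compact.

By section \ref{fredholm} and Theorem \ref{main1}, this applies to $\KW$ on $\mathcal B_n$, and it defines $a_n(K)$. The space $\mathcal B_n$ is connected, so the choice of orientation affects only the sign of $a_n$. Along an isotopy the label $n$ and the orientation are carried by continuity, and $a_n$ is constant. For all but finitely many $n$ there are no solutions, and $a_n=0$.

If $K$ is a straight line $\ell$, then Proposition \ref{liouville} and properties (a) and (b) show that $\M(K)$ consists of $\Psi_\ell$ alone. There $\L$ is injective by Lemma \ref{coercive}, and hence invertible by Lemma \ref{gauge}. So one of the $a_n$ is $\pm1$ and the others vanish. The same then holds for every long knot isotopic to a line, and a section with nonzero Euler number has a zero. This proves Theorem \ref{main2}. \qed

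\begin{thebibliography}{99}

\bibitem{KW} A.~Kapustin and E.~Witten, ``Electric-Magnetic Duality And The Geometric Langlands Program,'' Commun. Number Theory Phys. {\bf 1} (2007) 1--236.

\bibitem{W} E.~Witten, ``Fivebranes And Knots,'' Quantum Topol. {\bf 3} (2012) 1--137, arXiv:1101.3216.

\bibitem{GW} D.~Gaiotto and E.~Witten, ``Knot Invariants From Four-Dimensional Gauge Theory,'' Adv. Theor. Math. Phys. {\bf 16} (2012) 935--1086, arXiv:1106.4789.

\bibitem{MW1} R.~Mazzeo and E.~Witten, ``The Nahm Pole Boundary Condition,'' arXiv:1311.3167.

\bibitem{MW2} R.~Mazzeo and E.~Witten, ``The KW Equations And The Nahm Pole Boundary Condition With Knots,'' arXiv:1712.00835.

\bibitem{T2} C.~H.~Taubes, ``The $\R$-Invariant Solutions To The Kapustin-Witten Equations On $(0,\infty)\times\R^2\times\R$ With Generalized Nahm Pole Asymptotics,'' arXiv:1903.03539.

\bibitem{T1} C.~H.~Taubes, ``Sequences Of Nahm Pole Solutions To The $SU(2)$ Kapustin-Witten Equations,'' arXiv:1805.02773.

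\bibitem{LT} N.~C.~Leung and R.~Takahashi, ``Energy Bound For Kapustin-Witten Solutions On $S^3\times\R^+$,'' Int. Math. Res. Not. (2020).

\bibitem{HM1} S.~He and R.~Mazzeo, ``The Extended Bogomolny Equations And Generalized Nahm Pole Boundary Condition,'' Geom. Topol. {\bf 23} (2019) 2475--2517.

\bibitem{T4} C.~H.~Taubes, ``The Existence Of Instanton Solutions To The $\R$-Invariant Kapustin-Witten Equations On $(0,\infty)\times\R^2\times\R$,'' arXiv:2102.04290.

\bibitem{HM2} S.~He and R.~Mazzeo, ``Classification Of Nahm Pole Solutions Of The Kapustin-Witten Equations On $S^1\times\Sigma\times\R^+$,'' arXiv:1901.00274.

\bibitem{Mo} C.~S.~Morawetz, ``Time Decay For The Nonlinear Klein-Gordon Equation,'' Proc. Roy. Soc. London A {\bf 306} (1968) 291--296.

\bibitem{T3} C.~H.~Taubes, ``Lectures On The Linearized Kapustin-Witten Equations On $(0,\infty)\times Y$,'' arXiv:2008.09538.

\bibitem{DK} S.~K.~Donaldson and P.~B.~Kronheimer, {\it The Geometry Of Four-Manifolds}, Oxford University Press, 1990.

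\bibitem{CMS} K.~Cieliebak, I.~Mundet i Riera and D.~A.~Salamon, ``Equivariant Moduli Problems, Branched Manifolds, And The Euler Class,'' Topology {\bf 42} (2003) 641--700.

\end{thebibliography}

\end{document}
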